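\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\g}{\mathfrak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Polar foliations on noncompact symmetric spaces]{The structure of polar foliations on symmetric spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

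\begin{abstract}
We determine the structure of polar foliations on symmetric spaces of noncompact type, in any codimension and without assuming homogeneity. They are all obtained from foliations by points and foliations with sections of rank one, by means of products, orthogonal projections and canonical extensions. New inhomogeneous examples show that the rank one sections cannot always be confined to ambient spaces of rank one. We also classify the Riemannian foliations with minimal leaves on these spaces.
\end{abstract}

\maketitle

\section{Introduction}

A foliation of a complete Riemannian manifold is \emph{Riemannian} if its leaves are locally equidistant, and \emph{polar} if, in addition, the distribution orthogonal to the leaves is integrable. The integral manifolds of this distribution, called \emph{sections}, are complete and totally geodesic. When they are flat, the foliation is \emph{hyperpolar}. In this paper all foliations are smooth and have no singular leaves. Horospheres in a hyperbolic space form a polar foliation, and so do the orbits of any polar action without singular orbits. Foliations of the latter kind are called \emph{homogeneous}.

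In nonnegative curvature the general picture is known. Lytchak~\cite{Ly} proved that a polar foliation on a simply connected nonnegatively curved symmetric space, even with singular leaves, is a product of trivial foliations, hyperpolar foliations, and foliations with sections of constant curvature. See~\cite{Wi} for recent work on codimension two. If there are no singular leaves, the foliation is just the projection onto a factor.

Symmetric spaces of noncompact type carry many more polar foliations, and classification results have concentrated on the homogeneous ones. These have been determined in codimension one~\cite{BT03,So}, in the hyperpolar case~\cite{BDT}, and on spaces of rank one~\cite{DL2}. D\'iaz-Ramos and Lorenzo-Naveiro~\cite{DL} settled codimension two on irreducible spaces: a homogeneous polar foliation that is not hyperpolar is then a canonical extension from a boundary component of rank one. Much less is known without a group action. T\"oben~\cite{To} described the diffeomorphism type of polar foliations on Hadamard manifolds, and Dom\'inguez-V\'azquez~\cite{DV} showed that the canonical extension of~\cite{BT13} applies to inhomogeneous foliations. One cannot expect a finite list, since already the equidistant curves in $\R\mathsf H^2$ come in infinite-dimensional families.

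Our purpose is to describe all polar foliations on symmetric spaces of noncompact type. It turns out that all their flexibility comes from sections of rank one.

We need some notation; details are given in Section~\ref{sec:prelim}. Let $M=G/K$ be of noncompact type, with set of simple roots $\Lambda$. Each $\Phi\subseteq\Lambda$ determines a boundary component $B_\Phi$, an abelian group $A_\Phi$ with Lie algebra $\g a_\Phi$, and a nilpotent group $N_\Phi$ with Lie algebra $\g n_\Phi$. The $N_\Phi$-orbits are the fibers of a Riemannian submersion $\varrho_\Phi\colon M\to B_\Phi\times\g a_\Phi$. The pull-back of a foliation by $\varrho_\Phi$ is its \emph{canonical extension}. A polar foliation is \emph{reduced} if it is not congruent to a canonical extension with $\Phi\neq\Lambda$. By a \emph{polar submersion} we mean a Riemannian submersion whose fibers are the leaves of a polar foliation.

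\begin{thmx}\label{th:A}
Let $\F$ be a polar foliation on a symmetric space $M$ of noncompact type. Then there are a subset $\Phi\subseteq\Lambda$, a Riemannian product decomposition $B_\Phi=B_1\times\dots\times B_k$, and reduced polar submersions $\pi_i\colon B_i\to\Sigma_i$, each of one of the types
\begin{enumerate}[\rm (i)]
\item $\Sigma_i=B_i$ and $\pi_i=\id$,
\item $\Sigma_i=\R$,
\item $\Sigma_i$ is a symmetric space of noncompact type and rank one,
\end{enumerate}
such that $\F$ is congruent to the foliation by the fibers of
\[
M\xrightarrow{\ \varrho_\Phi\ }B_\Phi\times\g a_\Phi\xrightarrow{\ \pi_1\times\dots\times\pi_k\times\id\ }\Sigma_1\times\dots\times\Sigma_k\times\g a_\Phi=\Sigma'\times\R^d\longrightarrow\Sigma'\times V.
\]
Here $\R^d$ is the Euclidean factor, and the last map is the orthogonal projection onto a subspace $V\subseteq\R^d$. Conversely, every such composition is a polar submersion.
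\end{thmx}

In view of~\cite{BDT,DL}, one might expect that the spaces $B_i$ in (ii) and (iii) must have rank one. This is false in both cases. Recall that $M$ is \emph{split} if its isometry algebra is a split real form, as happens for $\mathsf{SL}(n,\R)/\mathsf{SO}(n)$.

\begin{thmx}\label{th:B}
Let $n\geq2$.
\begin{enumerate}[\rm (a)]
\item The space $\mathsf{SL}(n,\R)/\mathsf{SO}(n)$ carries an infinite-dimensional family of reduced polar foliations of codimension one.
\item The space $\mathsf{Sp}(n,\C)/\mathsf{Sp}(n)$ carries a reduced polar foliation with section $\R\mathsf H^2$.
\item If $M$ is split, then type {\rm (iii)} can be omitted from Theorem~\ref{th:A}.
\end{enumerate}
\end{thmx}

Thus, once homogeneity is dropped, the main theorem of~\cite{DL} remains true on split spaces and fails on $\mathsf{Sp}(n,\C)/\mathsf{Sp}(n)$. The following statements are read off from Theorems~\ref{th:A} and~\ref{th:B}.

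\begin{corollary}
On an irreducible symmetric space of noncompact type, a reduced polar foliation either consists of points or has sections of rank one.
\end{corollary}

\begin{corollary}
Let $\F$ be a polar foliation on $M$ whose sections have no Euclidean factor. If they have no factor of rank one, or if $M$ is split, then $\F$ is congruent to the orbit foliation of some $A_\Phi N_\Phi$. In particular, $\F$ is homogeneous.
\end{corollary}

A Riemannian foliation is \emph{harmonic} if all its leaves are minimal. The orbits of $A_\Phi N_\Phi$ have this property~\cite{Ta}; see also~\cite{Bu}. The harmonic examples among the homogeneous polar nonhyperpolar foliations of codimension two were identified in~\cite{DL}. Our last result needs no assumption on codimension, homogeneity or polarity.

\begin{thmx}\label{th:C}
The harmonic Riemannian foliations on a symmetric space of noncompact type are, up to congruence, the orbit foliations of the connected groups with Lie algebra $(\g a_\Phi\ominus V)\oplus\g n_\Phi$, where $\Phi\subseteq\Lambda$ and $V\subseteq\g a_\Phi$ is a subspace such that $\tr(\ad H\vert_{\g n_\Phi})=0$ for all $H\in V$.
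\end{thmx}

\begin{remark}
The spaces in Theorems~\ref{th:A} and~\ref{th:C} may be reducible, with any normalization of the metric on each factor. We do not enumerate the submersions of types (ii) and (iii), and we do not treat foliations with singular leaves.
\end{remark}

The paper is organized as follows. In Section~\ref{sec:prelim} we attach to a polar foliation a submanifold of $G$, which takes the place of the acting group. Section~\ref{sec:examples} contains the examples of Theorem~\ref{th:B}. Theorem~\ref{th:A} is proved in Section~\ref{sec:proofA}, and Theorems~\ref{th:B}(c) and~\ref{th:C} in Section~\ref{sec:proofC}.

\section{Preliminaries}\label{sec:prelim}

We refer to~\cite{Eb} for symmetric spaces and to~\cite{GW} for Riemannian foliations.

\subsection{Symmetric spaces and parabolic subalgebras}\hfill

It is convenient to allow a Euclidean factor. So let $M=G/K$ be the product of a symmetric space of noncompact type and a Euclidean space. Here $G$ is the product of the connected isometry group of the first factor and the translation group of the second, and $K$ fixes a point $o$. Let $\g g=\g k\oplus\g p$ be the Cartan decomposition and $\theta$ the Cartan involution. The metric on $\g p=T_oM$ extends to an invariant and $\theta$-invariant form $\B$ on $\g g$, which is a positive multiple of the Killing form on each simple ideal. We put $\langle X,Y\rangle=-\B(X,\theta Y)$, so that $\ad(X)^*=-\ad(\theta X)$. \emph{The symbol $\perp$ always refers to $\B$.} The elements of $\Ad(g)\g p$ are the transvections at $g\cdot o$.

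For $\Phi\subseteq\Lambda$, let $\g q_\Phi=\g l_\Phi\oplus\g n_\Phi$ be the corresponding parabolic subalgebra. Then $\g l_\Phi=\g q_\Phi\cap\theta\g q_\Phi$ and $\g n_\Phi=\g q_\Phi^\perp$, and $\g a_\Phi$ is the part in $\g p$ of the center of $\g l_\Phi$. The orbit of $\g l_\Phi$ through $o$ is $M_\Phi=B_\Phi\times\g a_\Phi$. The group $N_\Phi$ acts freely and polarly, with sections $nM_\Phi$, $n\in N_\Phi$, and $\varrho_\Phi$ is the quotient map.

We use two results on subalgebras of $[\g g,\g g]$. By Borel and Tits~\cite{BoT}, a subalgebra $\g w$ consisting of nilpotent elements lies in the nilradical of a parabolic subalgebra that contains the normalizer of $\g w$. By Mostow~\cite{Mo}, a reductive algebraic subalgebra, in particular a semisimple one, is stable under some Cartan involution.

For $H\in\g p$ we write $\lvert\ad H\rvert$ for the nonnegative square root of $(\ad H)^2$.

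\begin{lemma}\label{lem:busemann}
Let $f$ be a smooth function on $M$ with $\lvert\nabla f\rvert=1$, and let $\nabla f(g\cdot o)=g_*H$.
\begin{enumerate}[\rm (a)]
\item On the union of the lines parallel to $c(t)=g\Exp(tH)\cdot o$, the gradient of $f$ is the velocity field of these lines.
\item At $g\cdot o$ we have $-\lvert\ad H\rvert\leq g^*\operatorname{Hess}f\leq\lvert\ad H\rvert$. In particular, $g^*\operatorname{Hess}f$ vanishes on $\g p\cap\ker\ad H$, and its image is orthogonal to this space.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $f$ is $1$-Lipschitz and $c$ is a gradient line. Hence $-b_+\leq f-f(c(0))\leq b_-$, where $b_\pm$ are the Busemann functions of the two ends of $c$ that vanish at $c(0)$. Both inequalities are equalities on the lines parallel to $c$, and the Hessian of $b_\pm$ at $c(0)$ is $\lvert\ad H\rvert$.
\end{proof}

\subsection{Adapted frames}\hfill

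Let $\F$ be a polar foliation on $M$ and $\Sigma$ the section through $o$. By a theorem of Blumenthal and Hebda~\cite{BH}, a complete simply connected manifold with a totally geodesic foliation whose orthogonal distribution is integrable is diffeomorphic to a product, with the two foliations as factors. Thus $\F$ is given by a polar submersion $\pi\colon M\to\Sigma$ that is an isometry on each section and the identity on $\Sigma$. Every unit horizontal vector is a value of the gradient of $b\circ\pi$, for some Busemann function $b$ of $\Sigma$, and Lemma~\ref{lem:busemann} applies to $b\circ\pi$.

We define
\[
\g s=T_o\Sigma,\qquad \g h=[\g s,\g s]\oplus\g s,\qquad \g z=Z_{\g g}(\g h),\qquad \g l=\g h+\g z,\qquad \g u=\g l^\perp .
\]
Then $\g u$ is a semisimple $\g h$-module without nonzero invariant vectors, and hence $\g u\cap\g k=[\g s,\g u\cap\g p]$. Let $L\subseteq G$ be the connected subgroup with Lie algebra $\g l$, and let $I_\Sigma$ be the transvection group of $\Sigma$, whose Lie algebra is $\g h$. For $g\in G$ put $\varpi(g)=\pi\circ g\vert_\Sigma$. Let $P$ be the connected component of $e$ in the set $\{g\in G:\varpi(g)\in I_\Sigma\}$. The sections of $\F$ will be the submanifolds $g\Sigma$, $g\in P$. Tangent vectors of $G$ are identified with elements of $\g g$ by left translation.

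\begin{proposition}\label{prop:frames}
\begin{enumerate}[\rm (a)]
\item $P$ is a closed submanifold of $G$, $PL=P$, and $P\to M$ is a principal bundle with connected group $K\cap L$.
\item $T_gP=\g l\oplus W_g$, where $W_g\subseteq\g u$ is the graph of a linear map $\kappa\colon\g u\cap\g p\to\g u\cap\g k$. Moreover, $W_{gy}=\Ad(y^{-1})W_g$ for $y\in L$.
\item $[\g h,W_g]\perp W_g$.
\item For $H\in\g s$, the operator $S_H=-\ad(H)\kappa$ on $\g u\cap\g p$ is symmetric, and $-\lvert\ad H\rvert\leq S_H\leq\lvert\ad H\rvert$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g\cdot o$ be in the leaf through $o$. The horizontal lift $\g s\to T_{g\cdot o}M$, followed by $g_*^{-1}$, is an embedding of Lie triple systems. It extends to a homomorphism $\iota\colon\g h\to\g g$ that commutes with $\theta$. Move the point along the leaf, choosing $g$ so that $g^{-1}g'\in\g p$. The derivative $\iota'$ is a $1$-cocycle of $\g h$ with values in the semisimple module $\g g$. By Whitehead's lemma, it is a coboundary provided that, for $X$ in the center of $\g h$, the vector $\iota'(X)$ has no component in the centralizer of $\iota(\g h)$. This holds by Lemma~\ref{lem:busemann}(b), because $\iota'(X)$ is in the image of the Hessian of $\langle X,\pi\rangle$. Hence $\iota'=\ad(Z)\circ\iota$, and we may take $Z\in\g k$. The $K$-invariant polynomials on $\operatorname{Hom}(\g s,\g p)$, which separate orbits, are therefore constant along the leaf. So $g$ can be chosen with $\iota$ equal to the inclusion, that is, with $\varpi(g)=\id$.

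Multiplying on the right by transvections of $\Sigma$, we get elements $g$ with $\varpi(g)\in I_\Sigma$ over every point of $M$. They form a smooth reduction of the bundle $G\to M$ to a closed subgroup with Lie algebra $\g k\cap\g l$. Since $M$ is contractible, $P$ is a reduction to the identity component $K\cap L$.

Let $g\in P$ and $Z\in\g z\cap\g p$. Each geodesic of $g\Exp(Z)\Sigma$ is parallel to one of $g\Sigma$, and is thus horizontal by Lemma~\ref{lem:busemann}(a). So $\varpi(g\Exp Z)$ is an isometry of $\Sigma$ at bounded distance from $\varpi(g)$, and the two differ by a Euclidean translation. This gives $PL=P$, and (a) and (b) follow.

The component tangent to $\Sigma$ of a Killing field $Y\in\g g$ is the Killing field given by the $\g h$-component of $Y$. As $g\Sigma$ is horizontal for $g\in P$, the form $\varpi^{-1}d\varpi$ on $P$ is the $\g h$-component of $g^{-1}dg$. Comparing the two Maurer--Cartan equations, we see that $[W_g,W_g]$ has no $\g h$-component. This is (c).

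Finally, let $\lvert H\rvert=1$. Along a curve $g(t)$ tangent to $v+\kappa v\in W_g$ the map $\varpi$ is constant. So $g(t)_*H$ is the gradient of a fixed function $b\circ\pi$, and its covariant derivative is $g_*[\kappa v,H]=g_*S_Hv$. Now (d) follows from Lemma~\ref{lem:busemann}(b).
\end{proof}

For homogeneous foliations, (c) reflects the polarity criterion in~\cite[Theorem~4.1]{BDT}. We often write $W$ for $W_g$. Vector fields on $P$ are functions $a,b\colon P\to\g g$, and their Lie bracket is
\begin{equation}\label{eq:bracket}
a(b)-b(a)+[a,b],
\end{equation}
where $a(b)$ denotes the derivative of $b$ along $a$.

We record some consequences of (c) and (d). Let $H\in\g s$. If $v\in\g u\cap\g p$ commutes with $H$, then $S_Hv=0$. Hence
\begin{equation}\label{eq:kernel}
W\cap\ker\ad H\ \text{ projects isomorphically onto }\ \g u\cap\g p\cap\ker\ad H.
\end{equation}
It follows that the projection $\bar W$ of $W$ to $[H,\g u]$ has half the dimension of $[H,\g u]$. By (c), it is Lagrangian for the symplectic form $\omega_H(X,Y)=\B([H,X],Y)$. In particular,
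\begin{equation}\label{eq:eigen}
Y\in\g u,\quad Y\perp W,\quad [H,Y]=\lambda Y,\quad\lambda\neq0\quad\Longrightarrow\quad Y\in\bar W.
\end{equation}

Let $\g b\subseteq\g s$ be a maximal abelian subspace, and $\g g_\beta$, $\beta\in\g b^*$, its weight spaces. For a line $\ell\subseteq\g b^*$ that contains a nonzero weight, we put
\[
\g g_\ell=\bigoplus_{0\neq\beta\in\ell}\g g_\beta,\qquad \g g^\ell=\bigoplus_{\beta\notin\ell}\g g_\beta,\qquad W_\ell=W\cap(\g g_0\oplus\g g_\ell).
\]
We choose $H_\ell\in\g b$ so that the weights vanishing on $H_\ell$ are exactly those in $\ell$. Applying \eqref{eq:kernel} to each $H_\ell$ we obtain
\begin{equation}\label{eq:split}
W=\sum_\ell W_\ell .
\end{equation}
This is an analogue of the decomposition into curvature distributions in~\cite{Te}.

\subsection{The transvection algebra}\hfill

Let $\g t$ be the subalgebra of $\g g$ generated by the transvections along horizontal geodesics, that is, by the spaces $\Ad(g)\g s$, $g\in P$.

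\begin{lemma}\label{lem:reduced}
\begin{enumerate}[\rm (a)]
\item $\F$ is the canonical extension of a polar foliation on $M_\Phi$ if and only if $\g t\subseteq\g q_\Phi$.
\item $\F$ is congruent to the canonical extension of a reduced polar foliation.
\item $\F$ is reduced if and only if $\g t\supseteq[\g g,\g g]$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\g t\subseteq\g q_\Phi$, then $\g n_\Phi\perp\g t$, so the Killing fields in $\g n_\Phi$ are orthogonal to all sections. Thus $N_\Phi$ preserves each leaf, every section of $\F$ lies in some $nM_\Phi$, and $\F$ is the extension of its restriction to $M_\Phi$. Conversely, the transvections along $nM_\Phi$ lie in $\g q_\Phi$. This proves (a), and (b) follows by taking $\Phi$ minimal.

By (a), $\F$ is reduced if and only if $\g t$ lies in no proper parabolic subalgebra. Assume this, and let $\bar{\g t}$ be the algebraic hull of the projection of $\g t$ to $[\g g,\g g]$. It is reductive by the Borel--Tits theorem. By Mostow's theorem, $\g r=\Ad(g^{-1})\bar{\g t}$ is $\theta$-stable for some $g\in P$. The algebra $\g r$ contains the projection $\g h'$ of $\g h$. Differentiating $\Ad(g)\g h\subseteq\g t$, we see that it contains $[\g h,W_g]$, and hence $W_g$. Being $\theta$-stable, it contains $\g u\cap\g p$, and hence $\g u$. Now $\g h'$ and $\g u$ generate an ideal, because $\g z$ normalizes both. This ideal contains $\bar{\g t}$, so it must be $[\g g,\g g]$. Therefore $\bar{\g t}=[\g g,\g g]$, and $[\g t,\g t]=[\bar{\g t},\bar{\g t}]=[\g g,\g g]$. The converse is clear.
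\end{proof}

As in~\cite{Ly}, we will compose $\pi$ with polar submersions $\pi'\colon\Sigma\to\Sigma'$. The composition is polar, its sections being the lifts of those of $\pi'$ to the sections of $\pi$. This proves the converse in Theorem~\ref{th:A}. If the transvection algebra of $\pi'$ is all of $\g h$, then $\pi'\circ\pi$ and $\pi$ have the same transvection algebra.

\section{Examples of reduced polar foliations}\label{sec:examples}

On a space of noncompact type and rank one, the only nonreduced polar foliations are the horosphere foliations and the foliation with one leaf. So every such space has a reduced polar submersion onto $\R$, given by the solvable foliation of~\cite{BT03}. It also has one onto a hyperbolic plane, by~\cite[Theorem~3.1]{DL}. We now turn to higher rank.

\begin{proof}[Proof of Theorem~\ref{th:B}(a)]
Regard $M=\mathsf{SL}(n,\R)/\mathsf{SO}(n)$ as the space of inner products $q$ on $\R^n$ of determinant one. Let $C\subseteq\R^n\setminus\{0\}$ be a compact convex body with smooth boundary, and define
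\[
f(q)=\min_{v\in C}\log q(v,v).
\]
The minimum is attained at a unique point $v(q)\in\partial C$, where it is nondegenerate. So $f$ is smooth, and $\nabla f(q)$ is the gradient of $q'\mapsto\log q'(v,v)$ for $v=v(q)$. Its length is constant, because $\mathsf{SL}(n,\R)$ is transitive on $\R^n\setminus\{0\}$. Thus the level sets of $f$ form a polar foliation.

Call $v\in\partial C$ visible if its tangent hyperplane is $\{\lambda_v=1\}$ for a linear form $\lambda_v$ that is at least $1$ on $C$. The points $v(q)$ are exactly the visible points, and $f$ determines them. So we obtain an infinite-dimensional family. The algebra $\g t$ is generated by the traceless parts of the maps $v\otimes\lambda_v$. Let $U\neq\R^n$ be a $\g t$-invariant subspace. Then $\lambda_v(U)=0$ for all visible $v\notin U$, and by continuity for all visible $v$. These forms span $(\R^n)^*$, so $U=0$. Hence $\g t$ lies in no proper parabolic subalgebra.
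\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}(b)]
Let $\omega$ be the standard symplectic form of $\C^{2n}$, and $\sigma=\operatorname{Re}\omega$. Regard $M=\mathsf{Sp}(n,\C)/\mathsf{Sp}(n)$ as the space of conjugate linear maps $j$ such that $j^2=-1$ and $h_j(v,w)=\omega(v,jw)$ is a positive definite Hermitian form.

Let $Z$ be a real hyperplane of $e^{i\pi/4}\R^{2n}$. Then $\sigma\vert_Z=0$ and $Z\cap iZ=0$. The $\sigma$-orthogonal complement $C$ of $Z$ has real dimension $2n+1$, and $C/Z$ is a real symplectic plane. For $j\in M$, the complement of $Z$ in $C$ orthogonal for $\operatorname{Re}h_j$ is the $j$-invariant real plane $\Pi_j=C\cap jC$. The restriction of $\operatorname{Re}h_j$ to $\Pi_j\cong C/Z$ is an inner product $\pi(j)$ of determinant one. This defines a map
\[
\pi\colon M\to\mathsf{SL}(C/Z)/\mathsf{SO}(2)=\R\mathsf H^2.
\]

Let $v\in\Pi_j$ be a unit vector. Since $\omega(v,jv)=1$, the complex span $\C\Pi_j$ is a symplectic plane. Acting complex linearly on it, and trivially on its $\omega$-complement, $\mathsf{SL}(\Pi_j)$ becomes a subgroup of $\mathsf{Sp}(n,\C)$ normalized by $j$. Its orbit $\Sigma_j$ through $j$ is a totally geodesic hyperbolic plane. We have $\Pi_{j'}=\Pi_j$ for $j'\in\Sigma_j$, so $\pi\vert_{\Sigma_j}$ is a homothety. Its ratio does not depend on $j$, because all pairs $(j,v)$ are conjugate.

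The squared length of the class $v+Z$ for $\pi(j')$ is $\min_{w\in v+Z}h_{j'}(w,w)$. At $j'=j$ the minimum is attained at $v$, so this function of $j'$ has the same differential at $j$ as $h_{j'}(v,v)$. Let $X_v\in\g{sl}(\Pi_j)$ be given by $X_vv=v$ and $X_vjv=-jv$. A transvection $X$ at $j$ is Hermitian and anticommutes with $j$, so $2h_j(Xv,v)=\tr(XX_v)$. Hence the gradient of our function is a multiple of $X_v$, which is tangent to $\Sigma_j$. The differentials of these squared lengths span the cotangent space of $\R\mathsf H^2$. It follows that $\ker d\pi$ is the normal space of $\Sigma_j$. Thus, after rescaling, $\pi$ is a polar submersion with sections $\Sigma_j$.

Suppose that $\g t$ lies in a proper parabolic subalgebra. Then it preserves a complex $\omega$-isotropic subspace $U\neq0$. Since $\g{sl}(\Pi_j)\subseteq\g t$ acts irreducibly on $\C\Pi_j$, we get $\omega(U,\Pi_j)=0$ for all $j$. Let $v\in C$ not be a complex multiple of an element of $Z$. Such vectors are dense in $C$, by dimension. The real and imaginary parts of $\omega(v,\cdot)$ are independent on $C$, so there is $w\in C$ with $\omega(v,w)=1$. Some $j\in M$ maps $v$ to $w$, and then $v\in\Pi_j$. Therefore $\omega(U,C)=0$, which gives $U\subseteq Z\cap iZ=0$, a contradiction.
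\end{proof}

By the main theorem of~\cite{DL}, this last foliation is not homogeneous.

\section{Proof of Theorem~\ref{th:A}}\label{sec:proofA}

We keep the notation of Section~\ref{sec:prelim}. We first treat the case in which $W$ is an $\g h$-module, then irreducible sections of higher rank, and then flat sections.

\begin{proposition}\label{prop:invariant}
Assume that $[\g h,W_g]\subseteq W_g$ for all $g\in P$, and let $\g w_g$ be the subalgebra generated by $W_g$. Then $\dim\g u=2\dim W_g$, and $\g w=\Ad(g)\g w_g$ does not depend on $g\in P$, consists of nilpotent elements, and is normalized by $\g t$. In particular, $\g u=0$ if $\F$ is reduced.
\end{proposition}

\begin{proof}
We have $W=[\g h,W]\perp W$. The submodule $W+\theta W$ contains $\g u\cap\g p$, so it equals $\g u$. Hence $\dim\g u=2\dim W$ and $W=W^\perp\cap\g u$.

For vector fields $a,b,c$ with values in $W$, put $\varphi(a,b,c)=\B(a(b),c)$. This is a tensor, skew in $b$ and $c$. By \eqref{eq:bracket},
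\[
\varphi(a,b,c)-\varphi(b,a,c)=-\B([a,b],c).
\]
These two properties force $\varphi(a,b,c)=-\frac12\B([a,b],c)$, so $\varphi$ is an $\g h$-invariant trilinear form. By its definition, $\varphi$ is also $\g h$-invariant as a bilinear form in $(b,c)$, for fixed $a$. Hence $\varphi([\g h,W],W,W)=0$, that is, $\varphi=0$. This means that $W$ is constant along curves tangent to $W$.

For $a\in W_e$, the orthogonal projection of $a$ to $W_g$ is a bounded vector field on the closed submanifold $P$, so it is complete. Its integral curve through a point $g$ with $W_g=W_e$ is $g\Exp(ta)$. Therefore the connected group $\mathcal N$ with Lie algebra $\g w_e$ lies in $P$, and $W$ is constant on it. Since $W$ and $\g l$ span $TP$, and $L$ preserves the distribution $W$, we have $P=\mathcal NL$. Thus $\Ad(g)\g w_g=\g w_e$ for all $g\in P$. As $\g h$ normalizes each $\g w_g$, the algebra $\g t$ normalizes $\g w=\g w_e$.

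From $\g w\subseteq T_eP=\g l\oplus W_e$ we get $W_e\perp\g w$. So the ideal $\g w\cap\g w^\perp$ of $\g w$ contains $W_e$, and $\g w$ is $\B$-isotropic. By Mostow's theorem, $\B$ is nondegenerate on every semisimple subalgebra, so $\g w$ is solvable. Then $W_e=[\g h,W_e]$ lies in the bracket of $\g h+\g w$ with its radical. This bracket is an ideal of nilpotent elements, and it contains $\g w$.

If $\F$ is reduced, then $\g w$ is an ideal of $[\g g,\g g]$ by Lemma~\ref{lem:reduced}(c), so $\g w=0$.
\end{proof}

\subsection{Irreducible sections of higher rank}\hfill

\begin{lemma}\label{lem:higher}
If $\g h$ is simple of real rank at least two, then $[\g h,W]\subseteq W$.
\end{lemma}

\begin{proof}
Let $\g b\subseteq\g s$ be maximal abelian, and put $\g h_\gamma=\g h\cap\g g_\gamma$, $\g u_0=\g u\cap\g g_0$ and $W_0=W\cap\g u_0$. By \eqref{eq:kernel}, $\dim W_0=\dim(\g u_0\cap\g p)$. Let $\bar W_\ell$ be the projection of $W_\ell$ to $\g g_\ell$. By \eqref{eq:split}, $\bar W=\bigoplus_\ell\bar W_\ell$ is the Lagrangian subspace associated with a generic $H\in\g b$.

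Let $\gamma\notin\ell$ be a root of $\g h$, and let $E\in\g h_\gamma$ and $a\in W_\ell$. Then $[E,a]$ is orthogonal to $W$, and it is an eigenvector of $\ad H_\ell$ with nonzero eigenvalue. By \eqref{eq:eigen},
\begin{equation}\label{eq:move}
[\g h_\gamma,W_\ell]\subseteq\bar W\qquad\text{for }\gamma\notin\ell.
\end{equation}
If $a_0$ is the $\g u_0$-component of $a$, then $[E,a_0]$ is the component of $[E,a]$ in the line of $\gamma$, so it also belongs to $\bar W$. Since $\bar W$ is $\omega_H$-isotropic, $\B([E,a_0],[\theta E,a_0'])=0$ for all $a,a'\in W_\ell$.

Sum over orthonormal bases of all $\g h_\gamma$ with $\gamma\notin\ell$. We find that the projection of $W_\ell$ to $\g u_0$ is isotropic for $\B(\Omega\,\cdot,\cdot)$, where $\Omega=\sum\ad(E)^*\ad(E)$. The operator $\Omega$ commutes with $\theta$. It is positive definite on $\g u_0$, because these root spaces generate $\g h$. So the form is negative definite on $\g u_0\cap\g k$, and the projection has dimension at most $\dim(\g u_0\cap\g p)$. As it contains $W_0$, it equals $W_0$. Therefore $W=W_0\oplus\bar W$.

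Now fix a root $\gamma$. By \eqref{eq:move}, $\g h_\gamma$ and $\g h_{-\gamma}$ preserve the sum of the $\bar W_\ell$ with $\gamma\notin\ell$. Hence the root vector $H_\gamma\in\g b$, a multiple of $[E,\theta E]$, preserves each of these $\bar W_\ell$. For fixed $\ell$, the vectors $H_\gamma$ with $\gamma\notin\ell$ span $\g b$. Thus $\g b$ preserves $W$. Since $\g b$ was arbitrary, so does $\g s$.
\end{proof}

\begin{proposition}\label{prop:higher}
If $\F$ is reduced, then every simple ideal $\g h_1$ of $\g h$ of real rank at least two is an ideal of $\g g$.
\end{proposition}

\begin{proof}
Let $\pi_1$ be the composition of $\pi$ with the projection onto the factor of $\Sigma$ corresponding to $\g h_1$. Let $P_1$, $\g u_1$, $W^1$ be the objects associated with $\pi_1$. Then $P\subseteq P_1$ and $\g u_1\subseteq\g u$, and for $g\in P$ the space $W^1_g$ is the projection of $W_g$ to $\g u_1$. By Lemma~\ref{lem:higher}, $W^1$ is an $\g h_1$-module. Let $\g w$ be the algebra given by Proposition~\ref{prop:invariant} for $\pi_1$.

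We claim that $\g s$ preserves $W^1_g$ for $g\in P$. It suffices to consider $H\in\g s$ commuting with $\g h_1$. Choose a maximal abelian subspace $\g b\ni H$ of $\g s$, and put $\g b_1=\g b\cap\g h_1$. By \eqref{eq:split}, $[\g b_1,W^1]$ is the sum of the projections of $W_\ell$ to $\g g_\ell$, over the lines $\ell$ that do not vanish on $\g b_1$. On such a space $\g g_\ell$, the operator $\ad H$ agrees with an element of $\ad\g b_1$. So $\ad H$ maps $[\g b_1,W^1]$ into $W^1$. Since $[\g b_1,W^1]$ generates $W^1$ as an $\g h_1$-module, the claim follows.

Consequently, the transvection algebra of $\pi$ normalizes $\g w$. It contains $[\g g,\g g]$, so $\g w=0$. Thus $\g u_1=0$, that is, $\g g=\g h_1\oplus Z_{\g g}(\g h_1)$.
\end{proof}

\subsection{Flat sections}\hfill

In this subsection $\g s=\g h=\g b$ is abelian. Then $\g l=\g g_0$ and $\g u=\bigoplus_\ell\g g_\ell$, and $W$ is the direct sum of the spaces $W_\ell=W\cap\g g_\ell$. For a subspace $U\subseteq\g u$ we write $U_\ell=U\cap\g g_\ell$ and $U^\ell=U\cap\g g^\ell$. For an open ray $\rho\subseteq\g b^*$ we put $\g g_\rho=\bigoplus_{\beta\in\rho}\g g_\beta$. Let $D$ be the operator on $\g u$ that acts on $\g g_\beta$ as multiplication by $\lvert\beta\rvert$. It commutes with $\theta$, and on $\g g_\rho$ every element of $\ad\g b$ is a multiple of $D$.

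A piecewise smooth curve in $P$ tangent to $W_\ell$ will be called an \emph{$\ell$-curve}. Let $a$ and $b$ be vector fields with values in $W_\ell$ and $W_{\ell'}$, where $\ell\neq\ell'$. The three terms of \eqref{eq:bracket} lie in $\g g_{\ell'}$, in $\g g_\ell$, and in the sum of the remaining spaces $\g g_{\ell''}$. So each of them lies in $W$, and we obtain
\begin{equation}\label{eq:codazzi}
[W_\ell,W^\ell]\subseteq W^\ell,\qquad W_{\ell'}\text{ is constant along $\ell$-curves for }\ell'\neq\ell .
\end{equation}

We say that a subspace $U=\bigoplus_\rho U_\rho$ of $\g u$, with $U_\rho\subseteq\g g_\rho$, is \emph{admissible} if $R=(DU)^\perp\cap\g u$ satisfies
\[
R\subseteq U,\qquad [U_\rho,U_{\rho'}]\subseteq R\quad\text{whenever $\rho$ and $\rho'$ are not collinear}.
\]
With $\tau(X,Y,Z)=\B([X,Y],DZ)$, the second condition says that $\tau(U_{\rho_1},U_{\rho_2},U_{\rho_3})=0$ for any three pairwise noncollinear rays.

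\begin{lemma}\label{lem:pointwise}
For $g\in P$, let $U_\rho(g)$ be the projection of $W_g$ to $\g g_\rho$. Then $\bigoplus_\rho U_\rho(g)$ is admissible.
\end{lemma}

\begin{proof}
Let $\rho\subseteq\ell$. There is an operator $Q$ on $\g g_\rho$ such that $\kappa(1-\theta)E=(1+\theta)QE$, and then
\[
W_\ell=\{(1+Q)E-\theta(1-Q)E:E\in\g g_\rho\}.
\]
Choose $H\in\g b$ with $\ad H=D$ on $\g g_\rho$. Then $S_H(1-\theta)E=-(1-\theta)DQE$. By Proposition~\ref{prop:frames}(d), $Q$ is self-adjoint for $\langle D\,\cdot,\cdot\rangle$, and its eigenvalues $q$ lie in $[-1,1]$. The space $U_\rho$ is spanned by the eigenvectors with $q>-1$, and $\theta U_{-\rho}$ by those with $q<1$. So $R\cap\g g_\rho$ is the eigenspace with $q=1$, and $R\subseteq U$.

Let $\rho_1,\rho_2,\rho_3$ be pairwise noncollinear. We may assume that some positive combination of them is zero, since otherwise $\tau$ vanishes on $\g g_{\rho_1}\times\g g_{\rho_2}\times\g g_{\rho_3}$. No such combination exists if one or two of the rays are reversed. Let $E_i\in\g g_{\rho_i}$ be eigenvectors with eigenvalues $q_i$, put $w_i=(1+q_i)E_i-(1-q_i)\theta E_i$, and choose $H$ as above for $\rho_3$. Since $[w_1,w_2]\in W$ by \eqref{eq:codazzi},
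\[
0=\B([w_1,w_2],[H,w_3])=\Bigl(\prod_{i=1}^3(1+q_i)+\prod_{i=1}^3(1-q_i)\Bigr)\tau(E_1,E_2,E_3).
\]
If all $q_i>-1$, the first factor is positive, so $\tau(E_1,E_2,E_3)=0$.
\end{proof}

The spaces $U_\rho(g)$ may vary with $g$, and even their dimensions may jump. The next lemma replaces them by a single admissible subspace. The transport used in its proof is the usual one for totally geodesic foliations, applied to the foliation of $M$ by the parallel sets of $\ker\ell$; compare~\cite{BH}.

\begin{lemma}\label{lem:global}
There is an admissible subspace $U$ such that $\g t$ is contained in the subalgebra generated by $\g b$ and $U$.
\end{lemma}

\begin{proof}
Let $G_\ell$ be the centralizer in $G$ of $\ker\ell\subseteq\g b$, and let $g\in P$. Apply Lemma~\ref{lem:busemann}(a) to the functions $\langle H,\pi\rangle$, $H\in\ker\ell$. It shows that the fiber of $P$ over any point of $gG_\ell\cdot o$ lies in $gG_\ell$. So $P\cap gG_\ell$ is the restriction of the bundle $P$ to $gG_\ell\cdot o$. It is a connected submanifold tangent to $\g l\oplus W_\ell$. By \eqref{eq:codazzi} and Proposition~\ref{prop:frames}(b), the space $\Ad(g')W^\ell_{g'}$ is the same for all $g'\in P\cap gG_\ell$.

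Let $c\colon[0,1]\to P$ be a smooth $\ell'$-curve, with $\ell'\neq\ell$. The set
\[
\mathcal Q=\{(s,y)\in[0,1]\times G_\ell:c(s)y\in P\}
\]
is the pull-back of $P$ to $[0,1]\times G_\ell\cdot o$, and thus a closed submanifold. For $(s,y)\in\mathcal Q$, the vector $\Ad(y^{-1})(c^{-1}c')(s)$ lies in $W^\ell_{c(s)y}$, by the previous paragraph. Hence $\partial/\partial s$ is tangent to $\mathcal Q$. So if $c(0)y\in P$, then the whole curve $c(s)y$ lies in $P$ and is tangent to $W^\ell$. By \eqref{eq:codazzi}, $W_\ell$ is constant along it. In particular, if $c(0)y(t)$ is an $\ell$-curve with $y(0)=e$, then so is $c(s)y(t)$ for each $s$, and the spaces $W_\ell$ along these curves do not depend on $s$.

For $\rho\subseteq\ell$, let $\tilde U_\rho(g)$ be the span of the spaces $U_\rho(g')$, where $g'$ runs over the endpoints of the $\ell$-curves that start at $g$. We have just seen that $\tilde U_\rho$ is constant along $\ell'$-curves for $\ell'\neq\ell$. It is clearly constant along $\ell$-curves. So $\tilde U_\rho$ has a constant value $U_\rho$ on the set $\mathcal H$ of points reached from $e$ by concatenating such curves, for all lines. Put $U=\bigoplus_\rho U_\rho$.

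The condition $R\subseteq U$ holds because $U_\rho\supseteq U_\rho(e)$. Let $\rho_i\subseteq\ell_i$ be pairwise noncollinear. We know that $\tau(U_{\rho_1}(g),U_{\rho_2}(g),U_{\rho_3}(g))=0$ on $\mathcal H$. Along $\ell_1$-curves the last two spaces are constant, so we may replace $U_{\rho_1}(g)$ by $U_{\rho_1}$. Using $\ell_2$-curves and then $\ell_3$-curves, we replace the other two in the same way. Thus $U$ is admissible.

Finally, $P=\mathcal HL$, since $\g l$ and the $W_\ell$ span $TP$ and $L$ preserves each distribution $W_\ell$. We have $W_g\subseteq U$ on $\mathcal H$, so $\mathcal H$ lies in the connected group generated by $\Exp U$. As $L$ centralizes $\g b$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:algebra}
Let $U$ be admissible, and assume that the subalgebra generated by $\g b$ and $U$ contains $\g u$. Then $[\g g_\ell,\g g^\ell]=0$ for every line $\ell$.
\end{lemma}

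\begin{proof}
Let $\hat U$ be the smallest $D$-invariant subspace containing $U$, and put
\[
A=\lim_{t\to+\infty}e^{tD}U,\qquad C=\lim_{t\to-\infty}e^{tD}U.
\]
These three spaces are $\g b$-invariant. The space $A_\rho=A\cap\g g_\rho$ is spanned by the components $X^{\rm top}$ of longest weight of the vectors $X\in U_\rho$. Similarly, $C_\rho$ is spanned by the components $X^{\rm bot}$ of shortest weight. Take orthogonal complements in $\g u$. Then $\hat U^\perp$ is the largest $D$-invariant subspace of $R$, and $C^\perp=\lim_{t\to+\infty}e^{tD}R$. From $R\subseteq U$ we get $\hat U^\perp\subseteq\hat U$ and $C^\perp\subseteq A$, that is,
\begin{equation}\label{eq:sum}
\hat U+\theta\hat U=\g u=A+\theta C.
\end{equation}

\emph{Step 1: $\hat U^\ell$, $A^\ell$ and $C^\ell$ are $\ad(\g g_\ell)$-invariant.} Write $U^\ell=U^\ell_+\oplus U^\ell_-$ according to the sign of the weights on $H_\ell$. The elements of $U_\ell$ commute with $H_\ell$ and preserve $U^\ell_\pm$. Now $\hat U^\ell$ is the smallest $\ad H_\ell$-invariant subspace containing $U^\ell$, and
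\begin{equation}\label{eq:limit}
A^\ell=\lim_{t\to+\infty}\bigl(e^{t\ad H_\ell}U^\ell_+\oplus e^{-t\ad H_\ell}U^\ell_-\bigr).
\end{equation}
The same formula with $t\to-\infty$ gives $C^\ell$. So the three spaces are invariant under $U_\ell$, and hence under the subalgebra $\g t_\ell\subseteq\g l\oplus\g g_\ell$ generated by $\g b$ and $U_\ell$. For $\ell'\neq\ell$ we get $[U_{\ell'},\g t_\ell]\subseteq\hat U^\ell\subseteq\sum_{\ell''}\g t_{\ell''}$. Therefore $\sum_\ell\g t_\ell$ is the subalgebra generated by $\g b$ and $U$. It contains $\g u$ by hypothesis, so $\g t_\ell\supseteq\g g_\ell$, and Step~1 follows.

We will use the following remark. If a subspace $V$ is $\ad(\g g_\ell)$-invariant and $X\in\g g_\ell$ centralizes $V$, then the adjoint $-\ad\theta X$ of $\ad X$ also vanishes on $V$. Hence $X$ centralizes $\theta V$.

\emph{Step 2: a weight vector $Z\in R_\ell$ centralizes $\g g^\ell$.} We have $Z\perp\hat U$. Let $X\in\hat U_{\ell'}$ and $Y\in\g g_{\ell''}$, where the three lines are distinct. By Step~1, $[X,Y]\in\hat U$, so $\B([Z,X],Y)=\B(Z,[X,Y])=0$. Since $[Z,X]$ lies in the sum of these spaces $\g g_{\ell''}$, it vanishes. So $Z$ centralizes $\hat U^\ell$, and hence $\g g^\ell$, by the remark and \eqref{eq:sum}.

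\emph{Step 3: $[A_\ell,C^\ell]=0=[C_\ell,A^\ell]$.} Let $X\in U_\rho$ and $Y\in U_{\rho'}$ be nonzero, with $\rho$ and $\rho'$ not collinear. Among the brackets of a weight component of $X$ with one of $Y$, the vector $Z=[X^{\rm top},Y^{\rm bot}]$ is the only one in its ray. As $[X,Y]\in R$ and $R$ is graded by rays, $Z$ is a weight vector in $R$. By Step~2, $\theta Z$ commutes with $Y^{\rm bot}$. Thus $\B(Z,\theta Z)=\B(X^{\rm top},[Y^{\rm bot},\theta Z])=0$, and $Z=0$.

\emph{Step 4: comparison of traces.} Let $\rho\subseteq\ell$. For $X\in\g g_\rho$ and $Y\in\g g_{-\rho}$ we define
\[
\psi(X,Y)=\tr(\ad X\ad Y\vert_{A^\ell})-\tr(\ad X\ad Y\vert_{C^\ell}).
\]
This form is $\g b$-invariant. So $\psi(X,Y)=\B(D\Xi X,Y)$ for an operator $\Xi$ on $\g g_\rho$ that commutes with $D$. If $X\in U_\rho$ and $Y\in U_{-\rho}$, then $\ad X\ad Y$ preserves $U^\ell_\pm$ and commutes with $\ad H_\ell$. By \eqref{eq:limit}, both traces equal its trace on $U^\ell$, so $\psi(X,Y)=0$. Hence $\Xi U_\rho\subseteq R\cap\g g_\rho\subseteq U_\rho$. Since $\Xi$ commutes with $D$, it also preserves $A_\rho$ and $C_\rho$, and
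\[
\tr\Xi\vert_{A_\rho}=\tr\Xi\vert_{U_\rho}=\tr\Xi\vert_{C_\rho}.
\]
For $X\in A_\rho\cap\g g_\beta$, Step~3 gives
\[
\lvert\beta\rvert\langle\Xi X,X\rangle=\psi(X,-\theta X)=\tr\bigl(\ad X(\ad X)^*\vert_{A^\ell}\bigr)\geq0 .
\]
In the same way, $\lvert\beta\rvert\langle\Xi X,X\rangle=-\tr(\ad X(\ad X)^*\vert_{C^\ell})\leq0$ for $X\in C_\rho\cap\g g_\beta$. So all these numbers are zero. Together with Step~3, this shows that $A_\ell$ and $C_\ell$ centralize both $A^\ell$ and $C^\ell$. By the remark and \eqref{eq:sum}, they centralize $\g g^\ell$. Then so does $\g g_\ell=A_\ell+\theta C_\ell$.
\end{proof}

\begin{proposition}\label{prop:flat}
Let $\F$ be reduced and hyperpolar. Then the projection of $\g b$ to each simple ideal of $\g g$ has dimension one. Moreover, $M=B_1\times\dots\times B_k\times\R^m$, and $\pi$ is the composition of a product $f_1\times\dots\times f_k\times\id$ of reduced polar submersions $f_i\colon B_i\to\R$ with an orthogonal projection.
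\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:reduced}(c), \ref{lem:global} and~\ref{lem:algebra}, the spaces $\g g_\ell$ commute with each other. They are normalized by $\g l$, so they generate pairwise commuting ideals. Since $\g t\supseteq[\g g,\g g]$, the space $\g b$ projects nontrivially to every simple ideal. Hence $\g g$ is the direct sum of these ideals and its center. Let $B_\ell$ be the corresponding factors of $M$. The projection of $\g b$ to the ideal generated by $\g g_\ell$ is spanned by a unit vector $\xi_\ell$.

The formula $\nu_\ell(g\cdot o)=g_*\xi_\ell$, $g\in P$, defines a unit vector field tangent to the factor $B_\ell$. The space $T_gP=\g l\oplus\bigoplus_\ell W_\ell$ is the sum of its intersections with the ideals and the center. So $\nu_\ell$ is constant along the other factors. For $H\in\g b$ with central component $H_0$,
\[
\nabla\langle H,\pi\rangle=H_0+\sum_\ell\langle H,\xi_\ell\rangle\nu_\ell .
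\]
Thus $\nu_\ell=\nabla f_\ell$ for a function $f_\ell$ on $B_\ell$. Up to a constant, $\pi$ is the product of the $f_\ell$ and the identity, followed by the orthogonal projection of $\bigoplus_\ell\R\xi_\ell\oplus\R^m$ onto $\g b$. The transvection algebra of $f_\ell$ is a projection of $\g t$, so $f_\ell$ is reduced.
\end{proof}

\subsection{The general case}\hfill

By Lemma~\ref{lem:reduced}(b), it suffices to decompose a reduced polar foliation on a space $M$ that may have a Euclidean factor. Let $\Sigma=\Sigma_0\times\Sigma_1\times\dots\times\Sigma_r$ be the de Rham decomposition, with $\Sigma_0$ Euclidean. Write $\g h=\g h_0\oplus\dots\oplus\g h_r$ and $\pi=(\pi_0,\dots,\pi_r)$ accordingly.

Suppose that $\g g$ is a direct sum of two ideals, and that each $\g h_i$ lies in one of them. Then the horizontal distribution of $\pi_i$ is tangent to the corresponding factor of $M$, so $\pi_i$ depends only on that factor. Hence $\pi$ is a product of two polar submersions, and both are reduced. By Proposition~\ref{prop:higher}, we can split off in this way each $\Sigma_i$, $i\geq1$, of rank at least two. These factors are of type~(i).

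So assume that $\Sigma_1,\dots,\Sigma_r$ have rank one. Choose reduced polar submersions $f_i\colon\Sigma_i\to\R$, as in Section~\ref{sec:examples}, and put $X_i=\nabla f_i(o)$. The submersion $(\id\times f_1\times\dots\times f_r)\circ\pi$ is hyperpolar and has the same transvection algebra as $\pi$, so it is reduced. By Proposition~\ref{prop:flat}, the space $\g h_0\oplus\R X_1\oplus\dots\oplus\R X_r$ has one-dimensional projection to each simple ideal of $\g g$.

Suppose that $\g h_i$, $i\geq1$, projects nontrivially, and hence injectively, to a given simple ideal. The projections of $\g h_0$ and of $X_j$, $j\neq i$, are multiples of the projection of $X_i$, and they commute with the projection of $\g h_i$. Therefore they vanish. So each simple ideal of $\g g$ receives a nonzero projection from exactly one of $\g h_0,\dots,\g h_r$. It follows that $\pi$ is the product of $r$ submersions of type~(iii) and a reduced hyperpolar submersion. The latter is described by Proposition~\ref{prop:flat}, and the proof of Theorem~\ref{th:A} is complete.\qed

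\section{Proofs of Theorems~\ref{th:B}(c) and~\ref{th:C}}\label{sec:proofC}

In both cases we show that Proposition~\ref{prop:invariant} applies.

\subsection{Split spaces}\hfill

The factors of the boundary components of a split space are split. So let $M$ be split of rank $r$, and let $\pi\colon M\to\Sigma$ be a reduced polar submersion onto a space of noncompact type and rank one. We show that $M$ is a hyperbolic plane, so that $\pi$ is of type~(i). Composing with a reduced polar submersion of $\Sigma$ onto a hyperbolic plane, we may assume that $\g h\cong\g{sl}(2,\R)$. It suffices to prove that $W$ is an $\g h$-module, since then $\g u=0$ and $\g g=\g t=\g h$.

Choose $H\in\g s$ and $E$, $F=-\theta E$ in $\g h$ with $[H,E]=E$, $[H,F]=-F$ and $[E,F]=2H$. Write $\g u=\g u'\oplus\g u''$, where $\ad H$ has integer eigenvalues on $\g u'$ and noninteger ones on $\g u''$. Put $\g u_0=\g u\cap\ker\ad H$ and $W_0(g)=W_g\cap\g u_0$. On $\g u_0$, the Casimir operator of $\g h$ is positive definite and commutes with $\theta$. Hence the form $(z,z')=\B([E,z],[F,z'])$ on $\g u_0$ is nondegenerate. If $z,z'\in W_0$, then $[E,z]$ and $[F,z']$ lie in $\bar W$ by \eqref{eq:eigen}. So $W_0$ is isotropic for this form.

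For a $\theta$-stable subspace $\g v$, let $\epsilon(\g v)=\dim(\g v\cap\g p)-\dim(\g v\cap\g k)$. For a $\theta$-stable subalgebra, $\epsilon$ is at most the real rank, with equality in the split case. The centralizer $\R H\oplus\g z\oplus\g u_0$ of $H$ is split of rank $r$, and $\g z$ has real rank at most $r-1$. Thus $\epsilon(\g u_0)\geq0$. Since $\dim W_0=\dim(\g u_0\cap\g p)$ by \eqref{eq:kernel}, the isotropic space $W_0$ has exactly half the dimension of $\g u_0$.

Let $y=\Exp(tE)$ with $t\neq0$, and take $z\in W_0(g)$ and $z'\in W_0(gy)$. Then $\Ad(y)z'\in W_g$, and Proposition~\ref{prop:frames}(c) gives
\[
0=\B(\Ad(y)z',[F,z])=t\,(z',z).
\]
Hence $W_0(gy)=W_0(g)$. The same holds for $y=\Exp(tF)$, and so for every $y$ in the group generated by $\Exp\g h$. Therefore the $\g h$-module $W'$ generated by $W_0$ is contained in $W$, and $W'=[\g h,W']\perp W$. The submodules $W'\subseteq W'^\perp\cap\g u'$ have the same zero weight space $W_0$, so they are equal. It follows that $W=W'\oplus W''$, where $W''\subseteq\g u''$ is Lagrangian for $\omega_H$.

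The orthogonal complement of $W''$ in $\g u''$ is $[H,W'']$, and it contains $[E,W'']$ and $[F,W'']$. So $T_E=(\ad H)^{-1}\ad E$ and $T_F=(\ad H)^{-1}\ad F$ preserve $W''$. On a vector of weight $m$ in an irreducible submodule of $\g u''$ of highest weight $j$, we have
\[
\alpha:=(1+T_FT_E)^{-1}=\frac{m(m+1)}{j(j+1)},\qquad \alpha':=(1+T_ET_F)^{-1}=\frac{m(m-1)}{j(j+1)}.
\]
Hence $\ad H=(\alpha+\alpha')(\alpha-\alpha')^{-1}$ preserves $W''$, and then so do $\ad E$ and $\ad F$. This proves Theorem~\ref{th:B}(c).\qed

\subsection{Harmonic foliations}\hfill

Let $\F$ be a harmonic Riemannian foliation on a symmetric space $M$ of noncompact type, and let $c$ be a horizontal geodesic. The tangent spaces of the leaves along $c$ are spanned by holonomy Jacobi fields $Y_1,\dots,Y_k$. Since the leaves are minimal, $Y_1\wedge\dots\wedge Y_k$ has constant length. In a parallel frame its components are sums of terms $t^me^{\lambda t}$ with $\lambda\in\R$, and such a sum is bounded on $\R$ only if it is constant. So the vertical and horizontal spaces are parallel along $c$. This means that O'Neill's integrability tensor vanishes, and $\F$ is polar.

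Let $g\in P$ and $H\in\g s$. Up to sign, the shape operator of the leaf in the direction $g_*H$ is $S_H$ on $\g u\cap\g p$. It vanishes on the rest of the tangent space, which lies in $\g z$. The trace of the Riccati equation along $g\Exp(tH)\cdot o$ gives $\tr S_H^2=\tr(\ad H)^2$ on $\g u\cap\g p$. So the product of the nonnegative operators $\lvert\ad H\rvert-S_H$ and $\lvert\ad H\rvert+S_H$ has trace zero, and therefore vanishes. Its symmetric part gives $S_H^2=(\ad H)^2$.

For $X,Y\in\g s$ we have $S_X=-\ad(X)\kappa=-\kappa^*\ad X$, so $S_XS_Y=\kappa^*\ad(X)\ad(Y)\kappa$. Proposition~\ref{prop:frames}(c) yields $\kappa^*\ad([X,Y])\kappa=\ad[X,Y]$ on $\g u\cap\g p$. Adding this to the polarization of $S_H^2=(\ad H)^2$, we find
\[
\ad(X)\ad(Y)=S_XS_Y=\ad(X)\,\kappa\kappa^*\ad(Y)\qquad\text{on }\g u\cap\g p .
\]
As $\g u\cap\g k=[\g s,\g u\cap\g p]$, this gives $\kappa\kappa^*=\id$. Hence $\kappa[X,\kappa v]=\kappa\kappa^*[X,v]=[X,v]$, which says that $[X,v+\kappa v]\in W$. Thus $W$ is an $\g h$-module.

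By Proposition~\ref{prop:invariant} and the Borel--Tits theorem, we may assume, after conjugating by $K$, that $\g t\subseteq\g q_\Psi$ and $W_e\subseteq\g n_\Psi$ for some $\Psi\subseteq\Lambda$. Being $\theta$-stable, $\g h$ lies in $\g l_\Psi$. So $\g a_\Psi\subseteq\g z$, and
\[
\g u=(\g u\cap\g l_\Psi)\oplus(\g u\cap\g n_\Psi)\oplus\theta(\g u\cap\g n_\Psi).
\]
Since $\dim\g u=2\dim W_e$, the first summand is zero. Hence $\g l_\Psi\subseteq\g h+\g z$, and $\g h$ is an ideal of $\g l_\Psi$. This means that $\Sigma=B_\Phi\times V$, where $\Phi$ is a union of connected components of $\Psi$ and $V\subseteq\g a_\Psi\subseteq\g a_\Phi$. The sections in $M_\Psi$ are the parallel copies of $\Sigma$. By Lemma~\ref{lem:reduced}(a), $\F$ is the canonical extension of the projection $M_\Psi\to B_\Phi\times V$. This is the orbit foliation of the group $S$ with Lie algebra $(\g a_\Phi\ominus V)\oplus\g n_\Phi$.

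It remains to decide when the orbits of such a group $S$ are minimal, for any $\Phi$ and $V\subseteq\g a_\Phi$. The group $S$ acts freely and polarly with section $B_\Phi\times V$, and every transvection $X$ of this section normalizes $S$. Along the orbit of $\Exp(tX)$, the volume of a frame of Killing fields of $S$ is multiplied by $\exp(-t\tr(\ad X\vert_{\g n_\Phi}))$. So the leaves are minimal if and only if all these traces vanish. They do vanish for the transvections of $B_\Phi$, which lie in $[\g l_\Phi,\g l_\Phi]$. For $X\in V$ we obtain the condition in Theorem~\ref{th:C}.\qed

\begin{thebibliography}{99}

\bibitem{BDT} J.~Berndt, J.~C.~D\'iaz-Ramos, H.~Tamaru, Hyperpolar homogeneous foliations on symmetric spaces of noncompact type, \emph{J. Differential Geom.} \textbf{86} (2010), 191--235.

\bibitem{BT03} J.~Berndt, H.~Tamaru, Homogeneous codimension one foliations on noncompact symmetric spaces, \emph{J. Differential Geom.} \textbf{63} (2003), 1--40.

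\bibitem{BT13} J.~Berndt, H.~Tamaru, Cohomogeneity one actions on symmetric spaces of noncompact type, \emph{J. Reine Angew. Math.} \textbf{683} (2013), 129--159.

\bibitem{BH} R.~A.~Blumenthal, J.~J.~Hebda, De Rham decomposition theorems for foliated manifolds, \emph{Ann. Inst. Fourier} \textbf{33} (1983), no.~2, 183--198.

\bibitem{BoT} A.~Borel, J.~Tits, \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs.~I, \emph{Invent. Math.} \textbf{12} (1971), 95--104.

\bibitem{Bu} F.~E.~Burstall, Harmonic Riemannian submersions between Riemannian symmetric spaces of noncompact type, arXiv:2404.08596.

\bibitem{DL} J.~C.~D\'iaz-Ramos, J.~M.~Lorenzo-Naveiro, Codimension two polar homogeneous foliations on symmetric spaces of noncompact type, \emph{Adv. Math.} \textbf{472} (2025), 110295.

\bibitem{DL2} J.~C.~D\'iaz-Ramos, J.~M.~Lorenzo-Naveiro, Polar homogeneous foliations on symmetric spaces of rank one, arXiv:2606.27912.

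\bibitem{DV} M.~Dom\'inguez-V\'azquez, Canonical extension of submanifolds and foliations in noncompact symmetric spaces, \emph{Int. Math. Res. Not.} (2015), no.~22, 12114--12125.

\bibitem{Eb} P.~Eberlein, \emph{Geometry of nonpositively curved manifolds}, University of Chicago Press, 1996.

\bibitem{GW} D.~Gromoll, G.~Walschap, \emph{Metric foliations and curvature}, Birkh\"auser, 2009.

\bibitem{Ly} A.~Lytchak, Polar foliations of symmetric spaces, \emph{Geom. Funct. Anal.} \textbf{24} (2014), 1298--1315.

\bibitem{Mo} G.~D.~Mostow, Self-adjoint groups, \emph{Ann. of Math.} \textbf{62} (1955), 44--55.

\bibitem{So} I.~Solonenko, Homogeneous codimension-one foliations on reducible symmetric spaces of noncompact type, arXiv:2112.02189.

\bibitem{Ta} H.~Tamaru, Parabolic subgroups of semisimple Lie groups and Einstein solvmanifolds, \emph{Math. Ann.} \textbf{351} (2011), 51--66.

\bibitem{Te} C.-L.~Terng, Isoparametric submanifolds and their Coxeter groups, \emph{J. Differential Geom.} \textbf{21} (1985), 79--107.

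\bibitem{To} D.~T\"oben, Singular Riemannian foliations on nonpositively curved manifolds, \emph{Math. Z.} \textbf{255} (2007), 427--436.

\bibitem{Wi} S.~Wiesendorf, Hyperpolarity of polar foliations of codimension two, arXiv:2611.08480.

\end{thebibliography}

\end{document}
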